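\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\mysection}[1]{\section{\large\bf #1}}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newenvironment{ssect}[1]{\smallskip\noindent\refstepcounter{subsection}%
{\bf \thesubsection~#1}}{\smallskip}
\newenvironment{proof}{\noindent{\em Proof.}}{~$\blacksquare$\smallskip}

\newcommand{\K}{{\mathbb K}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cU}{{\cal U}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
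\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title{\Large\sc A Weak Local Uniformization Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every valuation ring containing an algebraically closed field
$k$ of characteristic $p>0$ is a filtered colimit of smooth $k$-algebras,
with no restriction on $p$ or on the dimension. This is the weak form of
Zariski's local uniformization conjecture. Geometrically, it says that every
variety receives a map from a smooth one through which all of its valuations
and arcs lift.
\end{abstract}

\mysection{Introduction}

Let $Z$ be a singular variety and $\alpha$ a rational differential form on
it. To decide whether $\alpha$ has poles, one pulls it back to a smooth
variety. The chains of polar homology \cite{KRT} are defined in this way, by
forms on smooth varieties mapping to $Z$. In characteristic zero nothing is
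lost by doing so. Hironaka's theorem provides a resolution $Y\to Z$, and every
valuation of the function field of $Z$ with a center on $Z$ lifts to $Y$.
Alterations do not have this property, since they lift a valuation only after
a field extension. In this paper we show that smooth varieties with the
lifting property exist in every characteristic.

In algebraic terms, the assertion is that valuation rings are {\it ind-smooth}:
every map from a finitely generated $k$-algebra to a valuation ring factors
through a smooth $k$-algebra. In characteristic zero this follows from
Zariski's local uniformization \cite{Z}. In characteristic $p$ it is known in
dimension at most three \cite{CP}, for Abhyankar valuations \cite{KK}, for
discrete valuations \cite{P}, and for perfect valuation rings \cite{AD}. The
last case follows from Temkin's uniformization after a purely inseparable
extension \cite{T}, which is the general result closest to ours. For
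resolution in large characteristic see the report \cite{PS}. Proofs of
resolution in all characteristics have been announced in \cite{Hu,Ti}; we have
not verified them and do not use them.

The method is easiest to see for a valuation of $k(u,w)$ under which $w$ is a
limit of algebraic functions of $u$. Translate $w$ to $w+a$ and let $|a|$
grow. At first the valuation does not change. Past a critical radius it becomes
a simpler valuation, and the translation identifies neighbourhoods of the two.
We call such a disc an {\it exit}. For a general function field the difficulty
is to find an exit without extending the field. The obstacles are curves such
as $g^p=w+\tau w^p+h$, which become discs only after a $p$-th root of $\tau$ is
adjoined.

We prove that exits always exist, by induction on the dimension over an
imperfect ground field. If the residue field has a nonzero differential, one
variable can be moved into the ground field. If it has none, and there is no
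exit, the small automorphisms of the completed field sweep out affinoids which
are homogeneous and isolated. This rigidity lets us follow a path from the
given valuation to an Abhyankar one, and at the end of the path we find a
contradiction.

Several ingredients come from elsewhere. Induction on the transcendence defect
is used in \cite{Ke,T}, and the case of curves is treated in \cite{Ku2,T}.
Lemma \ref{closed} combines optimal approximation by additive polynomials
\cite{DK} with Anderson's contraction argument for Cartier operators \cite{A}.
Lemma \ref{smoothing} is a smoothing argument of the type found in \cite{E,P}.

For the main line of argument it is enough to read Definition \ref{exit},
Theorems \ref{main} and \ref{exits}, and their proofs in \ref{pf2} and
\ref{pf1}. We stress that our smooth varieties may have larger dimension than
$Z$. The birational form of Zariski's conjecture is not proved here, and
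neither is resolution of singularities.

\mysection{Definitions}

\begin{ssect}{Norms.}\label{norms}
A valued field is a field of characteristic $p$ with a real non-archimedean
absolute value. The letter $q$ denotes a power of $p$. For a normed space or
algebra $M$ we write $M^\circ$ for the unit ball, $\wt M$ for its quotient by
the open unit ball, and $\hat M$ for the completion. A family $m_i$ is
{\it $\lambda$-orthogonal} if $\|\sum c_im_i\|\ge\lambda\max\|c_im_i\|$. Over a
complete field, a finite-dimensional normed space has a $\lambda$-orthogonal
basis adapted to any given flag, for every $\lambda<1$. Over a spherically
complete field one can take $\lambda=1$ \cite{BGR}. Such bases compute tensor
norms. They show, for instance, that if $K$ is complete and $m\in M\otimes_KL$,
then the two images of $m$ in $M\otimes L\otimes L$ satisfy
\begin{equation}\label{dist}
\|m_1-m_2\|=\dist(m,M)\,.
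\end{equation}

A {\it base field} is a spherically complete field with value group $\R_{>0}$
and infinite residue field. A {\it Gauss extension} of $L$ is the completion of
$L(a)$ for the norm $|\sum c_ma^m|=\max|c_m|\rho^m$, or an iteration of these.
An {\it ultraproduct} of valued fields is the ring of bounded families modulo
those tending to zero along a countably incomplete ultrafilter. It is a
spherically complete field, and an iterated ultrapower is an ultrapower. For
$F\subset E$ with $F$ complete, the map $E\otimes_FF^\cU\to E^\cU$ is isometric.

Let $\Omega$ be an algebraically closed base field and $K\subset\Omega$. We
shall use the following form of Kaplansky's theorem.
\begin{description}
\item (K) An embedding $y:K\to\Omega$ with $|y(g)-g|<|g|$ for all $g\ne0$
extends to an automorphism of $\Omega$ with the same property.
\end{description}
The property says that $y$ is the identity on the graded ring $\gr K$. Adjoin
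to both sides the same lifts of a transcendence basis of $\gr\Omega$ over
$\gr K$. Then pass to algebraic closures, using that the decomposition group
maps onto the automorphisms of the graded extension. Finally apply the
uniqueness of the maximal immediate extension of an algebraically closed field
\cite{Ka}.
\end{ssect}

\begin{defn}
An extension $L/K$ is strongly separable if $K\otimes_{K^p}L^p\to L$ is
isometric, that is, if families in $K$ which are $\lambda$-orthogonal over
$K^p$ remain so over $L^p$.
\end{defn}

\noindent
This property is transitive, holds for Gauss extensions, and passes to
ultraproducts of extensions of $K$. If $K$ is a base field, it means just that
$\wt L/\wt K$ is separable.

\begin{lemma}\label{amalg}
Let $K$ be complete, $L/K$ strongly separable, and $M\supset K$ a base field.
Then $L$ and $M$ embed over $K$ in a base field which is strongly separable
over $M$. If the hypotheses also hold with $L$ and $M$ exchanged, it can be
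chosen strongly separable over both. One prescribed element of $L\otimes_KM$
can be required to keep its norm.
\end{lemma}

\begin{proof}
Let $b_j\in M^\circ$ have residues independent over $\wt M^p$. If $l_i\in L$ are
$\lambda$-orthogonal over $K$, then the $l_i^p$ are $\lambda^p$-orthogonal over
$K$. Hence the tensor norm satisfies
\begin{equation}\label{ident}
\Big\|\sum b_ju_j^p\Big\|=\max\|u_j\|^p\,.
\end{equation}
Consider the smaller ring seminorms with $\|1\|=1$ which satisfy all the
identities (\ref{ident}), and also those for $L$ in the symmetric case. This
class is closed under decreasing limits and under passing to
$\|u\|_w=\lim\|w^nu\|/\|w\|^n$. So it has a minimal member, which is
multiplicative. By (\ref{ident}) the resulting valued field has separable
residue extension, and we take a maximal immediate extension of it. To preserve
the norm of $w$, start from $\|\cdot\|_w$ and keep the identity
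$\|wu\|=\|w\|\|u\|$ throughout.
\end{proof}

\begin{ssect}{Admissible fields.}
Let $C$ be a base field with $[C:C^p]<\infty$. A finitely generated valued
extension $E/C$ of transcendence degree $d$ is {\it admissible} if
$\wt E/\wt C$ is separable. Its {\it defect} (transcendence defect) is
$d-{\rm tr.deg}\,\wt E/\wt C$. If the defect is zero, $E$ is called
{\it Abhyankar}. In that case $\wt E/\wt C$ is finitely generated, and by the
stability theorem \cite{Ku1} every finite extension of $E$ satisfies
$n=\sum e_if_i$.

A {\it model} of $E$ is a smooth subalgebra $A$ with fraction field $E$, given
by equations with an invertible maximal Jacobian minor. We localize $A$ as
needed. We call $E$ {\it nondegenerate} if $[\hat E:C\hat E^p]=p^d$.
Equivalently, $[\hat E:\hat E^p]=[E:E^p]$, or again, all $C$-derivations of $E$
are bounded. Two admissible fields, one finite over the other, are
nondegenerate simultaneously. For $f\in E$ put
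$$
\|df\|=\dist(f,E^p)\,.
$$
If $E$ is nondegenerate, this is positive for all $f\notin E^p$.

A {\it point} of $E$ is an isometric $C$-homomorphism $y:g\mapsto g(y)$ from
$E$ to a complete valued field or to a Tate algebra over one. We write $x$ for
the inclusion of $E$ in its extensions. The distance between points is
$$
\delta(y,y')=\sup_{g\ne0}|g(y)-g(y')|/|g|\le1\,,
$$
and two points are {\it near} each other if $\delta<1$. A point over a field
$L$ is {\it regular} if $L/y(E)$ is strongly separable.
\end{ssect}

\begin{ssect}{Taylor series.}\label{taylor}
Let $E$ be nondegenerate. A {\it $\lambda$-basis} is a tuple
$t=(t_1,\dots,t_d)$ in $E$, with $|t_i|=1$, whose monomials $t^I$, $I_i<p$, form
a $\lambda$-orthogonal basis of $\hat E$ over $C\hat E^p$. These exist for all
$\lambda<1$. Indeed, in an inseparable step $M(t)/M$ of degree $p$ choose $t$
with $\dist(t,M)\ge\mu|t|$. If $\alpha$ has degree $<p$ over $M$, averaging its
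conjugates shows that $|t-\alpha|\ge\mu|t|$. Factoring polynomials of degree
$<p$, we see that $1,\dots,t^{p-1}$ are $\mu^{p-1}$-orthogonal.

By iteration, the monomials with $I_i<q$ are $\lambda^{(q-1)/(p-1)}$-orthogonal
over $C\hat E^q$. So the Hasse derivatives $\partial_t^{(m)}$ have norm at most
$\lambda^{-2|m|}$. For a point $y$ and $|\nu|<\lambda^2$, the series
$$
yh^t_\nu:\ g\longmapsto\sum_m(\partial_t^{(m)}g)(y)\,\nu^m
$$
is therefore a point at distance at most $|\nu|\lambda^{-2}$ from $y$.
\end{ssect}

\begin{lemma}\label{near}
(a) If $y'$ is near $y$ and $\lambda$ is close enough to $1$, then $y'=yh^t_\nu$
with $\nu=t(y')-t(y)$.\\
(b) A homomorphism from $A$ which is sufficiently close to $y$ on generators is
a point near $y$.\\
(c) Let $\partial_1,\dots,\partial_d$ be derivations of norm $\le\lambda^{-1}$
of a valued field $L$, and let $u_i\in L^\times$ satisfy
$|\det(\partial_ju_i/u_i)|\ge\lambda^d$. Then the monomials $u^I$, $I_i<p$, are
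$\lambda^c$-orthogonal over $\bigcap\ker\partial_j$, where $c=c(p,d)$.
\end{lemma}

\begin{proof}
(a) Two points at distance $\theta$ which agree on $t$ satisfy
$\theta\le\theta^p/\lambda$, as one sees by expanding over $\hat E^p$. So they
coincide if $\theta^{p-1}<\lambda$. Part (b) is the uniqueness in the implicit
function theorem, applied to the coordinates $t$. For (c), Cramer's rule gives
combinations $D_i$ of the $\partial_j$, of norm $\le\lambda^{-2d}$, with
$D_iu_j=\delta_{ij}u_j$. The monomials are joint eigenvectors with distinct
eigenvalues in ${\mathbb F}_p^d$, so the projections onto them are polynomials
in the $D_i$ over ${\mathbb F}_p$.
\end{proof}

Let $\K=\hat E^{\,\cU}$, for an ultrafilter on ${\mathbb N}$, and put
$\kappa=\wt\K$. This is a base field with $[\K:\K^p]<\infty$. A sequence of
$\lambda$-bases with $\lambda\to1$ gives a $1$-basis $\tau$ of $\K$ over $C\K^p$.
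We write $\partial^{(m)}$ and $h_\nu$, $|\nu|<1$, for its Hasse derivatives and
Taylor series. Each $\lambda$-basis of $E$ is also one of $\K$. Applying
Lemma \ref{near}(a) to $E$ and to $\K$, we find that over any extension of $\K$
the points near $x$ are exactly the points $h_\nu x=h_\nu|_E$, and that
$$
\delta(h_\nu x,h_{\nu'}x)=|\nu-\nu'|\,.
$$
The map $h_\nu$ is the identity on $\kappa$. Hence $h_\nu x$ is regular over any
strongly separable extension of $\K$.

\begin{defn}\label{exit}
A disc over a complete field $L\supset E$ is a $C$-homomorphism
$\phi:A\to L\langle a\rangle$ which equals $x$ at $a=0$. It is small on $g$ if
$\|\phi g-g\|<|g|$. Let $\Sigma_0\subset A$ lift a transcendence basis of
$\wt E/\wt C$. A disc is an exit if it is small on $\Sigma_0$ and
$\|\phi g\|>|g|$ for some $g\in A$. If $f\in A$ and $\|df\|>0$, a disc is
$f$-good if every coefficient of $\phi f$ lies at distance $<\|df\|$ from
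$L^p(f)$. We say that $E$ has an exit if it has one over $\hat E$.
\end{defn}

\noindent
The {\it critical radius} $\rho_0\in[0,1)$ of an exit is the largest radius on
which $\|\phi g\|\le|g|$ for all $g\in A$. On this radius, the reduction of
$\phi g$ for $|g|=1$ is a polynomial which is algebraic over
$\wt C(\wt\Sigma_0)$, hence constant. So $\phi$ is small on all of $E^\times$
there. By restricting to a radius slightly above $\rho_0$, we can make an exit
small on any given finite set. In particular, the choice of $A$ and $\Sigma_0$
does not matter.

\begin{lemma}\label{basic}
(a) If $E$ has an exit, or an $f$-good exit, over an ultrapower of $\hat E$,
then it has one over $\hat E$.\\
(b) A degenerate field has an exit with $\rho_0=0$, which can be taken $f$-good.\\
(c) A nondegenerate field has an exit if and only if it has a disc over $\hat E$
which is small on all of $E^\times$ but is not near $x$. An exit restricted to
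its critical radius is such a disc.
\end{lemma}

\begin{proof}
Take a tuple of polynomials in $a$ with constant term $x$, on which the Jacobian
minor is small and the equations of $A$ hold to high precision. Newton's method
corrects it to a disc. So the existence of an ($f$-good) exit is witnessed by
finitely many strict inequalities, which gives (a). It also follows that every
disc is a limit of discs converging on a larger radius.

For (b), translate a separating coordinate $u$ for which $\partial/\partial u$
is unbounded, and restrict to a small radius.

For (c), suppose an exit were near $x$ on its critical radius. By Lemma
\ref{near}(a) it would be $xh^t_\nu$ with $\nu=\phi t-t$, and would stay near $x$
on a larger radius. This is impossible. Conversely, given the disc, we may
assume by Lemma \ref{near}(b) that it converges on a slightly larger radius. If
it were not an exit there, the Schwarz lemma would make it near $x$ on radius
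$1$.
\end{proof}

\begin{ssect}{Unipotent groups.}
Let $\kappa_0$ be an infinite field. The principal part of an additive
polynomial $P(y_1,\dots,y_n)$ is the sum $P_0=\sum c_iy_i^{q_i}$ of its leading
terms in each variable. It is {\it anisotropic} if it has no nontrivial zero.
This property persists over separable extensions. We need three facts from
Tits' theory \cite[App.~B and C.4.1]{CGP}.
\begin{description}
\item (U1) A unipotent group scheme of finite type has a largest split subgroup.
This subgroup is an affine space as a variety, and its formation commutes with
separable extensions of $\kappa_0$.
\item (U2) A smooth commutative group killed by $p$ which contains no $\Ga$ has
the form $\{P=0\}$, with $P_0$ anisotropic.
\item (U3) A smooth unipotent group $G$ which is not split has a nontrivial
quotient of the kind in (U2).
\end{description}
For (U3), use the component group if $G$ is disconnected. If $G$ is connected
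and $G/[G,G]G^p$ is split, then each quotient of the lower $p$-central series is
generated by images of affine spaces, so that $G$ is split.
\end{ssect}

\begin{lemma}\label{isog}
Let $U$ be a smooth unipotent group of positive dimension. Let
$H_1\subset H_2\subset\cdots$ be finite normal subgroup schemes with
schematically dense union. Then $U/H_i$ contains $\Ga$ for large $i$.
\end{lemma}

\begin{proof}
The hypotheses pass to the identity component, to the derived group if it is
nontrivial, and in the commutative case to $pU$ if it is nontrivial. So we may
assume that $U$ is commutative and killed by $p$. Such groups correspond to
finitely generated modules $M={\rm Hom}(U,\Ga)$ over $\kappa_0[{\rm Fr}]$
\cite[IV.3.6]{DG}. The submodules $M_i={\rm Hom}(U/H_i,\Ga)$ decrease and have
zero intersection. Filter $M$ by degree with respect to a set of generators.
The linearized Frobenius $\gr_jM\to\gr_{j+1}M$ is surjective, hence bijective
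for $j\ge j_0$. For large $i$, the module $M_i$ has no nonzero element of degree
$\le j_0$. Then $\gr M_i$ is free, so $M_i$ is free and $U/H_i$ is a vector
group.
\end{proof}

\mysection{Valuation rings and smooth varieties}

Let $k$ be an algebraically closed field of characteristic $p>0$.

\begin{theo}\label{main} {\bf (Weak local uniformization)}
Every valuation ring containing $k$ is a filtered colimit of smooth
$k$-algebras.
\end{theo}

\begin{cor}
For every variety $Z$ over $k$ there is a morphism $Y\to Z$, with $Y$ smooth and
of finite type, through which every $k$-morphism from the spectrum of a
valuation ring to $Z$ lifts.
\end{cor}

\noindent
Indeed, we may take $Z$ affine. If each $Y$ failed for some valuation ring, the
ordinary ultraproduct of these rings, over the directed set of finite disjoint
unions of such $Y$, would contradict the theorem. It follows that a rational
form on $Z$ is regular at all valuations centered on $Z$ exactly when it is
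regular on the components of $Y$ dominating $Z$. For this purpose $Y$ serves as
well as the resolution used in \cite{KRT}.

Theorem \ref{main} will be deduced in \ref{pf1} from the following statement,
whose proof takes most of this section.

\begin{theo}\label{exits}
An admissible field of positive defect has an exit. It has an $f$-good exit for
every $f$ with $\|df\|>0$.
\end{theo}

\begin{ssect}{Additive equations.}
Let $F$ have divisible value group and infinite residue field. We call $F$
{\it additively closed} if its immediate extensions are strongly separable and
the following holds. Let $P$ be an additive polynomial over $F^\circ$ whose
principal part has anisotropic reduction, and let $h\in F$. If $|P(y)-h|\le1$
has a solution in an extension with separable residue extension, then it has
one in $F$.
\end{ssect}

\begin{lemma}\label{closed}
The following fields are additively closed: the completion of an elementary
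subfield of a base field, and the completion of an unramified algebraic
extension of $C(\xi_1,\dots,\xi_m)$ with the Gauss norm.
\end{lemma}

\begin{proof}
Since $P$ and $h$ can be perturbed, it suffices to treat an elementary subfield
$F$ of a base field, and a finite unramified extension $F$ of $C(\xi)$. In both
cases finite-dimensional $F^q$-subspaces of $F$ have orthonormal bases. This
gives the first condition.

Put $\|y\|=\max|y_i|^{q_i}$. By anisotropy, $|P(y)|=\|y\|$ whenever $\|y\|>1$.
So the nonempty sets $\{|P(y)-h|\le R\}$, $R\ge1$, are nested products of balls.
Suppose there is a solution in an extension as above, and let $y\in F^n$ have
$|P(y)-h|>1$. After scaling, the residue of $h-P(y)$ is a value of $\wt P_0$ over
a separable extension. The argument is unique, by anisotropy, hence rational.
Thus
\begin{equation}\label{improve}
h-P(y)=P_0(\eta)+\mbox{a smaller term},\qquad \eta\in F^n,
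\end{equation}
and $y$ can be improved. Over a base field $\max(1,|P(y)-h|)$ attains its
minimum, and so it does over an elementary subfield. This settles the first
case.

In the second case let $q=\max q_i$. Orthogonal projection onto the
$F^q$-subspace $P_0(F^n)$ gives an additive map $\pi:F\to F^n$ with
$\pi P_0={\rm id}$ and $\|\pi u\|\le|u|$. Put
$$
\Psi(y)=y+\pi(h-P(y))=\pi\big(h-(P-P_0)(y)\big)\,.
$$
On a normal projective model of $F/C$, let $H(y)$ be the maximum of the divisors
$q_i\,{\rm div}_\infty y_i$. The map $P_0\pi$ is $F^q$-linear and Frobenius is
finite. Hence, if $H(y)$ is supported on a fixed, large enough, finite set of
primes, then $H(\Psi y)\le H(y)/p+D_0$ for a fixed divisor $D_0$ with the same
support. So $\Psi$ preserves the finite-dimensional $C$-space
$\{H(y)\le2D_0\}$. This space is spherically complete, so $\max(1,|P(y)-h|)$
attains a minimum on it. By (\ref{improve}), $\Psi$ improves every $y$ at which
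this function exceeds $1$. The minimum is therefore $1$.
\end{proof}

\begin{lemma}\label{core}
Let $F$ be complete and additively closed, with maximal immediate extension
$\cF$. Let $M$ be a normed $F$-algebra such that all norms on $M\otimes\cF$ lie in
$|F|$. Then an inverse limit of split unipotent $\wt F$-groups acts on the
algebra $\wt{M\otimes\cF}$, with ring of invariants $\wt M$. The action is
unitriangular for every flag in $M$.
\end{lemma}

\begin{proof}
By (\ref{ident}), the algebra $R=\wt{\cF\otimes_F\cF}$ is geometrically reduced
over $\wt F$. Let $W\subset M$ be finite-dimensional, with a flag, and choose a
triangular orthonormal basis of $W\otimes\cF$ with diagonal entries in $F$. Its
two pull-backs to $\cF\otimes\cF$ differ by an integral unitriangular matrix $g$,
and $g_{13}=g_{12}g_{23}$. Let $G$ be the closure of the image of
$\tilde g:\Spec R\to GL$. It is geometrically reduced. Since $R\otimes R$ embeds
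in the reduction of $\cF^{\otimes3}$, it is closed under multiplication. So $G$ is
a smooth unipotent group. Its invariants are $\wt W$, by (\ref{dist}). The groups
for different $W$ are compatible with each other and with multiplication in $M$.

If $G$ is not split, it has a nontrivial quotient $\{\wt P=0\}$ with $\wt P_0$
anisotropic. Lift $\wt P$ to $P$ with the same monomials. The coordinates on the
quotient give additive cocycles $\chi_i\in R$. Apply to the third factor of the
cocycle identity an $F$-linear functional $\ell$ with $\ell(1)=1$ and norm close
to $1$. This shows that $\chi_i$ is the reduction of $y_i\otimes1-1\otimes y_i$
for some $y_i\in\cF$. Since $\wt P(\chi)=0$, (\ref{dist}) gives $h\in F$ with
$|P(y)-h|<1$. Choose $y^0\in F^n$ with $|P(y^0)-h|\le1$. Then $|y-y^0|\le1$ by
anisotropy. As $\cF/F$ is immediate, $\dist(y_i,F)<1$. So $\chi=0$, a
contradiction.
\end{proof}

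\begin{lemma}\label{cell}
Let $A_L$ be a smooth domain over a base field $L$, with a multiplicative norm
whose fraction field is Abhyankar over $L$. Let $B$ be its reduction and $\cA$
its completion. Suppose that, after an extension of $\wt L$, some group acts on
$B$ locally finitely and unipotently, with only constant invariants. Then $B$ is
smooth of finite type, and $\cA^\circ$ is a smooth formal lift of $B$.
\end{lemma}

\begin{proof}
Every nonzero stable ideal contains a nonzero invariant. So each finitely
generated stable subalgebra is, geometrically, the ring of functions on a single
orbit. A birational equivariant map of orbits is an isomorphism, and $\Frac B$
is finitely generated. Hence $B$ is smooth of finite type.

Let $\cB^\circ$ be a smooth formal lift of $B$, with generic fibre $\cB$. Hensel's
lemma gives an isometric map $\cB\to\cA$. Let $\cH$ be the completed fraction
field of $A_L$, and let $t\subset A_L$ lift a separating transcendence basis of
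$\Frac B$. By the stability theorem, $\cH$ is unramified over the completion of
$L(t)$. The same holds for any $t'$ with $|t'-t|<1$, since $t\mapsto t'$ extends
to an automorphism of $\cH$. Taking $t'\subset\cB$, we see that $\Frac\cB$ is dense
in $\cH$. Ideals of $\cB$ are strictly closed \cite[5.2.7]{BGR}, so every element
of $\cH$ has a best approximation in $\cB$. For an element of $\cA$, a nonzero
error would have its reduction in $B$ and could be decreased. So $\cA=\cB$.
\end{proof}

We call the affinoid $N$ with algebra $\cA$ a {\it cell}, and put
$\wt N=\Spec B$. Points of $\wt N$ lift to $N$. Polynomial curves in $\wt N$ lift
to analytic discs with prescribed center, and residue classes of rational points
are open polydiscs. If a disc in $N$ has nonconstant reduction, we can approximate
it by an overconvergent one and enlarge the radius slightly. The result leaves
$N$; we call this {\it thickening}.

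If $W$ is a large enough finite-dimensional subspace of $A_L$, then $N$ is defined
by the inequalities $|g|\le\|g\|$, $g\in W$. Indeed, once $W$ contains generators
of $A_L$ and lifts of generators of $B$, the cell is a connected component of
this Weierstrass domain. One more function removes the other components.

Suppose now that $A_L$ comes from a model $A$ of $E$, that $[L:L^p]<\infty$, and
that $E\subset\cA$ isometrically. Put $A_1=A[f^{1/p}]$, give $A_1\otimes L$ the
norm $\|g^p\|^{1/p}$, and let $B_1$ be its reduction. It is finite over $B$. Fix a
complete flag exhausting $A_1$. An automorphism of $B_1$ is {\it triangular} if it
preserves $B$ and is unitriangular for the induced flag. Triangular automorphisms
form a unipotent group scheme of finite type.

\begin{lemma}\label{goodlift}
Let $y\in N(L')$ and $L'_1=L'(f(y)^{1/p})$. Let $B\to\wt{L'}[a]$ be a curve through
$\tilde y$ which extends to $B_1\to\wt{L'_1}[a]$. Then, for any lift $\phi$ of the
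curve, the coefficients of $\phi f$ lie at distance $<\|df\|$ from $(L'_1)^p$.
This applies to the orbit of $\tilde y$ under a polynomial curve of triangular
automorphisms.
\end{lemma}

\begin{proof}
The ring $\cA^\circ$ is finite and locally free over its $p$-th powers. So there
is $g\in\cA$ for which $u=f-g^p$ has least norm, and $\|u\|\le\|df\|$. We may
assume $u\ne0$. Then, after scaling, $\tilde u$ is a $p$-th power in $B_1$. Hence
$\phi u$ is congruent to a series with coefficients in $(L'_1)^p$.
\end{proof}

We prove Theorem \ref{exits} for all $C$ at once, by lexicographic induction on
the pair ($d$, defect).

\begin{prop}\label{visible}
Let $E$ have positive defect. Suppose that either\\
(i) $\wt E\ne\wt C\wt E^p$, and the theorem holds in transcendence degree $<d$; or\\
(ii) $\wt E/\wt C$ is algebraic, and the theorem holds for smaller pairs.\\
Then $E$ has an $f$-good exit.
\end{prop}

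\begin{proof}
By Lemma \ref{basic}(b) we may assume $E$ nondegenerate. Let
$\xi_1,\dots,\xi_m\in E$ lift a $p$-basis of $\wt E/\wt C$. Let $F\subset\hat E$ be
the completed unramified extension of $C(\xi)$ whose residue field is the
algebraic closure of $\wt C(\tilde\xi)$ in $\wt E$. Then $\wt E/\wt F$ is separable
and $\wt E=\wt F\wt E^q$ for all $q$. Also $F\ne\hat E$, because $m<d$.

Put $L=F^\cU$ and $E'=EL\subset\K$. The field $E'$ is admissible over $L$, of
transcendence degree at most $d-m$, and $\|df\|$ is the same in $E'$ as in $E$. In
this proof $A$ denotes a model of $EF$ over $F$, and $B$ is the reduction of
$A\otimes_FL\subset E'$. Whenever $\wt E=\wt F$, Lemma \ref{core} for $A_1$ and
Lemma \ref{amalg} give the following.
\begin{description}
\item $(*)$ After a separable extension of $\wt L$, a limit of split groups acts
triangularly on $B_1$, and its only invariants in $B$ are the constants.
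\end{description}

It is enough to find an $L$-linear $f$-good disc over $\K$ which is small on
$\Sigma_0$ and increases the norm of some element of $A\otimes L$. Indeed, if it
were not an exit for $E$, it would extend to an isometry on $\hat E$. This
isometry fixes $F$, so the disc would be bounded by the tensor norm. Lemma
\ref{basic}(a) then applies.

Suppose that $E'$ has positive defect. In case (i) its transcendence degree is
less than $d$. In case (ii), $(*)$ shows that $B\ne\wt L$ contains no nonconstant
algebraic element, so $E'$ has defect less than $d$. In both cases induction
supplies the disc.

Suppose that $E'$ is Abhyankar. In a finitely generated extension of $\wt L$, an
element lying in $\wt L\,\wt{E'}^q$ for all $q$ is algebraic. Since $\wt E$ and
$\wt L$ are linearly disjoint over $\wt F$, we get $\wt E=\wt F$. By $(*)$ and Lemma
\ref{cell} we have a cell of positive dimension containing $x$. Nonzero elements
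of $A$ have constant reduction on it. By (U1), a split group of triangular
automorphisms over $\wt L$ acts transitively on $\Spec B$. Some polynomial curve in
this group moves $\tilde x$. Lift the orbit by Lemma \ref{goodlift}, and thicken.
\end{proof}

The next two lemmas explain why $f$-good exits are needed.

\begin{lemma}\label{ascend}
Let $E_1=E(f^{1/p})\ne E$ be admissible and nondegenerate. If $E$ has an $f$-good
exit, then $E_1$ has an exit.
\end{lemma}

\begin{proof}
An orthonormal basis of $C$ over $C^p$ stays orthonormal over $\hat E_1^p$, which
contains $f$. Hence $\dist(f,C\hat E^p)=\|df\|$. So there are $\lambda$-bases, with
$\lambda\to1$, such that $f=g^p+ct_1$, $c\in C$, $|c|\ge\|df\|$.

Restrict the exit to its critical radius, rescale, and replace $a$ by $a^p$. Then
$\phi f=u^p+e$, where $u\in\hat E_1\langle a\rangle$, $e(0)=0$ and
$\|e\|<\|df\|$. Put $\phi'=\phi h^t_\nu$ with $\nu=(-e/c,0,\dots,0)$. Then
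$\phi'f=(u+\phi'g-\phi g)^p$, so $\phi'$ extends to $E_1$. It is near $\phi$ on
$E$. Hence it is small on $E_1^\times$ and not near $x$, and Lemma \ref{basic}(c)
applies.
\end{proof}

\begin{lemma}\label{start}
If $E$ has positive defect, there is a subfield $L\supset C$, with $E/L$ separable
of transcendence degree one, such that $E^qL$ has an exit for some $q$.
\end{lemma}

\begin{proof}
After a small perturbation, $\Sigma_0$ is part of a separating transcendence
basis. So we can choose $L\supset\Sigma_0$. Let $X$ be a smooth affine curve over
$L$ with function field $E$, and let $M$ be the completion of $EL^{1/p^\infty}$.
Over the completed algebraic closure of $L$, the valuation is a point of type 1
or 4. By semistable reduction it lies in a closed disc $D\subset X^{\rm an}$
\cite[3.6.1]{B}. This disc has a coordinate over a finite Galois extension $L'$ of
the completion of $L^{1/p^\infty}$.

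Let $G={\rm Gal}(ML'/M)$. The $G$-conjugates of $D$ contain $x$, so they are
nested, and therefore equal. Normalize a coordinate $\eta$ on $D$ to vanish at $x$
with $M$-rational differential. Then $\|\sigma\eta-\eta\|<\|\eta\|$ for
$\sigma\in G$. Taking $q$-th roots of an element of $G$-trace $1$ in the perfect
field $L'$, we find $\ell$ of trace $1$ with $|\ell|$ arbitrarily close to $1$.
Then $\sum\sigma(\ell\eta)$ is an invariant coordinate. So $D$ is an $L$-linear
disc over $M$. Its Gauss point differs from the given valuation, so it is an
exit. As in Lemma \ref{basic}(a), such an exit exists already for some $EL^{1/q}$.
Now raise to the $q$-th power.
\end{proof}

\begin{prop}\label{hard}
Let $E$ be nondegenerate, with $\wt E=\wt C\wt E^p$ transcendental over $\wt C$, and
let the theorem hold for smaller pairs. If $E$ has an exit, then it has an
$f$-good exit.
\end{prop}

\noindent
The proof ends in \ref{pfhard}. Until then we keep these hypotheses and
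{\it assume that $E$ has no $f$-good exit}. We may suppose $C$ algebraically closed
in $E$.

\begin{ssect}{The cells $N_r$.}\label{Nr}
Fix $\omega\in\Sigma_0$ and put
$$
s=\sup_{m\ne0}|\partial^{(m)}\omega|\in(0,1]\,.
$$
If the supremum is attained, the only {\it level} is $r=\infty$. If it is not,
the levels are the numbers $r\in(0,s)$.

A {\it spray} of level $r$ is a point $\psi:E\to\hat E\langle a_1,\dots,a_l\rangle$
which is near $x$, equals $x$ at $a=0$, and has $\|\psi\omega-\omega\|\le r$. Sprays
in separate variables can be composed. For a point $y$ over a field $L$ and
$g\in A\otimes_CL$, put
$$
\|g\|_{r,y}=\sup_\psi\|(y\psi\otimes1)g\|\,.
$$
This is a directed supremum, so it is a multiplicative norm. Let $N_r(y)$ be the
set of homomorphisms $y'$ from $A$ to extensions of $L$ such that
$|g(y')|\le\|g\|_{r,y}$ for all $g$.

The supremum is bounded by the tensor norm. So on $W\otimes\hat E$, for
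$W\subset A$ finite-dimensional, it converges uniformly. Therefore the norm on
$W\otimes L$ is the base change along $y$ of the norm on $W\otimes\hat E$, and its
formation commutes with ultraproducts of points. We note three further properties.
\begin{description}
\item (N1) If a point $y'$ lies in $N_r(y)$, then $\|\cdot\|_{r,y'}=\|\cdot\|_{r,y}$.
\item (N2) If $y'$ is near $y$ and $s\,\delta(y,y')<r$, then $y'\in N_r(y)$.
\item (N3) Given finitely many $g\in A\otimes\K$, there is a $C$-automorphism
$\sigma$ of $\K$ with $\sigma x\in N_r(x)$ and $|g(\sigma x)|=\|g\|_{r,x}$. On a
further ultrapower $\K'$, one $\sigma$ does this for all $g\in A\otimes\K$.
\end{description}
For (N1), write $(\psi\otimes1)g=\sum g_ma^m$. Composition of sprays gives
$\|g_m\|_{r,y}\le\|g\|_{r,y}$, so $\|g\|_{r,y'}\le\|g\|_{r,y}$. The two norms have
the same determinant on each $W$, hence agree. (N2) follows from Lemma
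\ref{near}(a). For (N3), specialize sprays at suitable $a\in(C^\circ)^l$. This gives
automorphisms of $\hat E$, and we take their ultraproducts.
\end{ssect}

\begin{lemma}\label{stay}
Let $\phi$ be an $f$-good disc over an ultrapower of $\hat E$, small on $\Sigma_0$,
with $\|\phi\omega-\omega\|<r$. Then $\phi$ lies in $N_r(x)$.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(a), $\phi$ is not an exit. So on any smaller radius it is near
$x$, and has the form $xh^t_{\nu(a)}$. Approximating $\nu$ by a polynomial and
lifting the coefficients to $\hat E$, we write it as a limit of sprays of level
$r$.
\end{proof}

\begin{lemma}\label{iscell}
For every point $y$ over a base field, $N_r(y)$ is a cell. Its elements $y'$ are
points and satisfy $|g(y')-g(y)|<|g|$ for $g\in E^\times$. Two points in the same
residue class are near each other. For $r\le r'$, the map $\wt N_r\to\wt N_{r'}$ is
geometrically equivariant for a unipotent group which is transitive on $\wt N_r$.
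\end{lemma}

\begin{proof}
By base change it suffices to check the hypotheses of Lemma \ref{cell} for $x$ over
$\K$. Let $E'=\Frac(A\otimes\K)$ with the norm $\|\cdot\|_{r,x}$. By (N3) it embeds
in $\K'$ through $\sigma x$. So $E'$ is admissible over $\K$, and $\|df\|$ is the
same in $E'$ as in $E$.

Let $\xi_r\in E'$ be $\omega-\omega(x)$ divided by a constant of absolute value
$\min(r,s)$. If $r<s$, take a spray $\psi=xh^t_{ca}$ with
$\|\psi\omega-\omega\|=r$. If $r=\infty$, take $\psi=h_ax$ on the open polydisc. The
polydisc $\sigma\psi$ is centered at $\sigma x$, and lies in $N_r(x)$ by (N1). So it
induces a $\kappa$-homomorphism $\wt{E'}\to\wt{\K'}[[a]]$, under which
$\tilde\xi_r$ is not constant. Hence $\tilde\xi_r\notin\kappa\wt{E'}^q$ for large
$q$, and so $\wt{E'}\ne\kappa\wt{E'}^p$.

If $E'$ had positive defect, Proposition \ref{visible}(i) would give it an $f$-good
exit, small on $\Sigma_0$ and on $\xi_r$. This is a disc centered at $\sigma x$ which
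leaves $N_r(\sigma x)$. Applying $\sigma^{-1}$ contradicts Lemma \ref{stay}. So $E'$
is Abhyankar.

Since $\wt E=\wt C\wt E^q$ for all $q$, the elements of $\wt E$ are then algebraic
over $\kappa$. As $B$ has a $\kappa$-point, the elements of $A$ have constant
reduction. Let $\Omega\supset\K$ be an algebraically closed base field. Consider its
$C$-automorphisms which are trivial on $\wt\Omega$ and send $x$ into $N_r(x)$. By
(N1), their action on the coefficients of $A\otimes\Omega$ preserves the norms of all
levels $r'\ge r$. On the reductions this action is unitriangular. By (K) and (N3),
the orbit of $\tilde x$ is dense in $\Spec B$. Lemma \ref{cell} now applies. The
assertion about residue classes is the Schwarz lemma.
\end{proof}

Write $B_r\subset B_{1,r}$ for the reductions of $A\otimes\K$ and $A_1\otimes\K$ at
level $r$. For regular points, the norm on $A_1\otimes L$ commutes with strongly
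separable extensions of the base field $L$, because its reduction stays reduced.

\begin{lemma}\label{nosplit}
Let $r\le r'$, and let $B'\subset B_1'$ be the images of $B_{r'}\subset B_{1,r'}$ in
$B_{1,r}$. Let a split group, over a separable extension of $\kappa$, act
triangularly on $B_1'$. If $r'<\infty$, assume that it fixes the image of
$\tilde\xi_{r'}$. Then the action is trivial.
\end{lemma}

\begin{proof}
By (U1) we may assume that the group is defined over $\kappa$. If it acts
nontrivially on $B_1'$, then it does so on $B'$. By (N3), some polynomial curve in the
group then moves the reduction of a point $\sigma x\in N_r(x)$. By Lemma
\ref{goodlift}, the orbit lifts to an $f$-good disc in $N_{r'}$, centered at
$\sigma x$, on which $\omega$ varies by less than $r'$. Thicken it and apply
$\sigma^{-1}$. This contradicts Lemma \ref{stay}.
\end{proof}

\begin{ssect}{Distance to a cell.}
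For each level choose a finite-dimensional $W_r\subset A$ which defines $N_r$ and
contains $1$, $\omega$ and generators of $A$. For a point $x'$ over $L$ and any
$C$-homomorphism $y:A\to L$, put
$$
D_r(y,x')=\log\sup\{\,|g(y)|:\ g\in W_r\otimes L,\ \|g\|_{r,x'}\le1\,\}\ \ge0\,.
$$
This vanishes exactly when $y\in N_r(x')$. It is unchanged by extension of $L$ and
commutes with ultraproducts. So, by (N1), if $y_i$ are points with
$D_r(y_i,x_i)\to0$, then the ratio of the norms at $y_i$ and at $x_i$ tends to $1$
on every finite-dimensional subspace of $A_1$.
\end{ssect}

\begin{lemma}\label{isolated}
For each level $r$ there is $\eps>0$ with the following property. If $x'$ and $y$ are
regular points with $D_r(y,x')\le\eps$ and $|\omega(y)-\omega(x')|\le r$, then
$y\in N_r(x')$. Consequently, for $r<r'$, regular points with $D_r(y,x')$ small enough
satisfy $y\in N_{r'}(x')$.
\end{lemma}

\begin{proof}
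Suppose there are counterexamples with $D_r$ arbitrarily small. We construct regular
points $x_w$ indexed by finite binary words. Put $x_{w0}=x_w$. To get $x_{w1}$, use
Lemma \ref{amalg} to attach a counterexample $(x',y)$ with $x'=x_w$, and put
$x_{w1}=y$. All the $x_w$ are regular over one base field $L$. If the counterexamples
shrink fast enough with the length of $w$, the norms $\|\cdot\|_{r,x_w}$ on
$A_1\otimes L$ converge along every infinite word, uniformly on finite-dimensional
subspaces. Moreover, different infinite words give different norms on $W_r\otimes L$.

By Lemma \ref{amalg}, the quotient norms on the graded pieces of our flag in $A_1$ are
the same for all regular points. Choose a $C$-basis of $A_1$, adapted to the flag, for
which they equal $1$. Let $F_0$ be a countable elementary subfield of $L$ over which the
following are defined in this basis: the algebra $A_1$, the subspaces $A$ and $W_r$, the
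function $\xi_r$ at $x_\varnothing$, and a triangular orthonormal basis for each $x_w$.
Then all the limit norms come from $F=\hat F_0$. Only countably many norms on $W_r$ have
an orthonormal basis over $F$, since such a basis can be taken over $F_0$. Choose a
limit norm which has none.

For this norm, Lemmas \ref{closed} and \ref{core} give a nontrivial triangular action of
a split group, which fixes $\tilde\xi_r$. The norm belongs to the ultraproduct
$x_\infty$ of the $x_w$ along the chosen word, and this is a regular point. Use Lemma
\ref{amalg} to join $\cF$ with $L^\cU$ over $F$, and then to join the result with $\K$,
identifying $x_\infty$ with $x$. We obtain an action which contradicts Lemma
\ref{nosplit}.
\end{proof}

\begin{lemma}\label{stable}
Suppose that $s$ is not attained. There are a level $r_1$ and a subset $z$ of the
coordinates $\nu_1,\dots,\nu_d$ with the following properties.\\
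(a) Let $y$ and $x'\in N_r(y)$ be points over a base field, for any level $r$. Then
$N_{r_1}(y)$ contains a point near $x'$ over the same field.\\
(b) If $x'$ is near $x$, then $N_{r_1}(x')$ contains a point $h_\nu x$ with $z=0$ over
the same field.\\
(c) For each level $r_2$ there is $\theta<1$ such that two points $h_\nu x$,
$h_{\nu'}x$ with $z=0$, which lie in one cell of level $r_2$, satisfy
$|\nu-\nu'|\le\theta$.
\end{lemma}

\begin{proof}
The image of $\wt N_r$ in $\wt N_{r'}$ is an orbit of a unipotent group, so it is smooth
and closed. Its dimension stabilizes as $r'\to s$. Choose $r_0$ for which the stable
dimension $e$ is greatest, and let $Y_r\subset\wt N_r$ be the image of $\wt N_{r_0}$. We
consider only $r$ with $\dim Y_r=e$. The maps $Y_r\to Y_{r'}$ are surjective, with finite
fibres and constant rank. Each $\wt N_r$ maps onto $Y_{r'}$ for $r'$ close to $s$. We shall
show that the maps $Y_r\to Y_{r'}$ are eventually isomorphisms.

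Let $\mu$ be coordinates on the residue class of $x$ in $N_r$. Its points are
$h_{\nu(\mu)}x$, where $\nu(\mu)\in\K^\circ[[\mu]]^d$. By (N1), applying $h_{\nu(\mu)}$
to coefficients preserves the unit ball of $A_1\otimes\K$. This gives a homomorphism
$$
\alpha:B_{1,r}\to B_{1,r}[[\mu]]\,,
$$
compatible with change of level. Wherever $\tilde\nu(\mu)=0$, it is $\kappa$-linear and
triangular, and it carries the point $\mu$ to $\tilde x$. Let $e_0$ be the greatest rank
of $d\tilde\nu$ on the spaces $T_{\tilde x}Y_r$. Fix $r$ attaining it, and choose $e_0$
coordinates $z$ with independent differentials there.

Suppose that $e_0<e$. Choose a nonconstant formal curve $c(a)$ in $Y_r$ through $\tilde x$
on which $z=0$. A tangent vector killed by $d\tilde\nu$ lifts to one of length $<1$ in the
coordinates $\nu$. By (N2) it maps to zero in $\wt N_{r'}$, for $r'$ close to $s$. Then
$Y_r\to Y_{r'}$ has constant rank $e_0$. As $z$ factors through this map, its differential
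has kernel $\ker dz$ along $c$. So the image of $c$ is $c_1(a^p)$, and we can repeat the
argument with $c_1$. Thus, for every $q$, the curve $c$ becomes a series in $a^q$ in some
$Y_{r'}$. In particular $\tilde\nu(c)=0$. Let $U$ be the smooth connected group generated
by the formal curve $\alpha(c)$ of triangular automorphisms. Let $H_{r'}$ be the kernel of
its action on the image of $B_{1,r'}$. Each truncation of $\alpha(c)$ lies in some
$H_{r'}$, so these kernels are dense in $U$. Each $U/H_{r'}$ has positive dimension, because
$c$ stays nonconstant. Apply Lemma \ref{isog} to such a quotient of least dimension. It
gives a $\Ga$ which is forbidden by Lemma \ref{nosplit}, as the image of
$\tilde\xi_{r'}$ is zero.

Hence $e_0=e$, and the maps $Y_r\to Y_{r'}$ are \'etale. Suppose they are not eventually
isomorphisms. Then the fibres over $\tilde x$ grow without bound. A point of such a fibre
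lifts, over an unramified extension of $\K$, to a point of $N_r$ in the residue class of
$x$ in $N_{r'}$. The lift has the form $h_\nu x$. Applying $h_\nu$ to coefficients gives a
triangular automorphism of $B_{1,r}$ which carries the given point to $\tilde x$. On
$B_{1,r'}$ it is the value of $\alpha$ at $\mu=0$, so it is trivial there. Let $U$ be the
Zariski closure of the group generated by all these automorphisms, over $\kappa^{\rm sep}$.
Again the kernels $H_{r'}$ are dense and all $U/H_{r'}$ are infinite. This is the same
contradiction.

So the maps are isomorphisms from some level $r_1$ on, and $z$ gives formal coordinates on
each $Y_r$. Being geometric, the first assertion holds at every point $y$. For (a), reduce
$x'$ at a high level. The reduction lies in $Y_{r'}\simeq Y_{r_1}$, and we lift it to
$N_{r_1}(y)$. For (b) and (c), note that $h_\nu$ transports the cells at $x$ to those at
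$h_\nu x$ without changing the series $\tilde\nu(\mu)$. Then (b) is the implicit function
theorem.

For (c), choose $r\ge r_1$ so that $\wt N_{r_2}$ maps into $Y_r$. The two points are near
each other. So they have the same reduction at a high level, and hence at level $r$. On their
residue class take the coordinates $(z,g)$, where $g$ lifts equations of $Y_r$. We have
$|g|\le\theta<1$ on $N_{r_2}$, with $\theta$ independent of the points. The Schwarz lemma
gives (c).
\end{proof}

\begin{ssect}{Paths.}\label{paths}
Extend the derivations $\partial_j=\partial/\partial\tau_j$ to Gauss extensions of $\K$,
killing the new variables. Fix \'etale coordinates $u$ on $A$, and put
$J(y)=\det\partial_j(u_i(y))$. For a finite set $\Sigma$ with
$\Sigma_0\subset\Sigma\subset A\setminus0$, let $\cP_\Sigma$ be the set of homomorphisms $y$
from $A$ to Gauss extensions of $\K$ such that
$$
|g(y)-g(x)|<|g|\quad(g\in\Sigma)\,,\qquad |J(y)|\ge|J(x)|\,.
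$$
An ultraproduct of elements $y_\Sigma\in\cP_\Sigma$, as $\Sigma$ grows, is a point $y$. It is
regular, by Lemma \ref{near}(c), since for every $\lambda$-basis $t$ we have
$|\det\partial_j(t_i(y))|\ge|\det\partial_jt_i|\ge\lambda^d$.

We construct a path in $\cP_\Sigma$. Take an exit of $E$ which is small on $\Sigma$, and run
through its Gauss points of radii $\rho\in[0,1]$. The endpoint defines an admissible valuation
on $E$. Its residue field contains $\wt\Sigma_0$ and a nonconstant polynomial in $a$, so its
defect is smaller. If this defect is positive, the induction hypothesis gives a further exit
which is small on $\Sigma$, and we continue along it. After finitely many segments the
valuation is Abhyankar. It then has a $1$-basis $t$, lifting a separating transcendence basis
of the residue field. The last segment consists of the Gauss points of radii $\rho<1$ on a
curve $t_i\mapsto t_i+a^{n_i}$, chosen so that the reduction of $\omega$ is a nonconstant series.

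On each segment $J$ is a power series in $a$, so $|J|$ does not decrease. Thus the path lies in
$\cP_\Sigma$. Along it $|\omega(y)-\omega(x)|$ is continuous and nondecreasing, starts at $0$,
and tends to $1$.
\end{ssect}

\begin{ssect}{Proof of Proposition \ref{hard}.}\label{pfhard}
Suppose first that $s$ is attained. Then $s=\|\omega-\omega(x)\|_{\infty,x}<1$ by Lemma
\ref{iscell}. Take $\eps<\log(1/s)$ as in Lemma \ref{isolated}. Each path contains some
$y_\Sigma$ with $D_\infty(y_\Sigma,x)=\eps$. Their ultraproduct is a regular point which
contradicts that lemma.

Now suppose that $s$ is not attained. Take $r_1$ from Lemma \ref{stable}, a level $r_2>r_1$,
and the corresponding $\theta$. Fix $\theta'\in(\theta,1)$ and levels $r_5>r_4>r_3$, with
$r_3>\max(r_2,s\theta')$. By Lemma \ref{isolated}, choose $\eps_3$ such that regular points with
$D_{r_3}\le\eps_3$ lie in one cell of level $r_4$. Then choose $\eps>0$ such that, for any
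homomorphism $y$ and point $x'$, the inequality $D_{r_1}(y,x')\le\eps$ implies the following:
\begin{description}
\item a) $D_{r_3}(y,x')\le\eps_3$ and $|\omega(y)-\omega(x')|\le r_2$;
\item b) if also $D_{r_1}(y,x'')\le\eps$, and $x'$, $x''$ are regular, then $x''\in N_{r_2}(x')$.
\end{description}
Such an $\eps$ exists by (N1) and Lemma \ref{isolated}, applied to an ultraproduct of
counterexamples. We say that $x'$ {\it shadows} $y\in\cP_\Sigma$ if $x'$ is a point near $x$,
over the same field as $y$, with $D_{r_1}(y,x')<\eps$.

\smallskip
{\it Step 1. For $\Sigma$ large, the following holds. If $y\in\cP_\Sigma$, and $x'$ is a point near
$x$ over the same field with $D_{r_3}(y,x')\le\eps_3$, then some point of $N_{r_5}(x')$ shadows $y$.}

Otherwise take an ultraproduct $(y,x')$ of counterexamples $(y_\Sigma,x'_\Sigma)$. Both points are
regular, so $x'\in N_{r_4}(y)$. By Lemma \ref{stable}(a) there is $x''\in N_{r_1}(y)$ near $x'$. Write
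$x''=x'h^t_\nu$, and lift $\nu$ to define $x''_\Sigma=x'_\Sigma h^t_{\nu_\Sigma}$. Both
$D_{r_1}(y_\Sigma,x''_\Sigma)$ and $D_{r_4}(x''_\Sigma,x'_\Sigma)$ tend to $0$. By Lemma \ref{isolated},
almost all the $x''_\Sigma$ are shadows of the required kind.

\smallskip
{\it Step 2. Fix such a $\Sigma$ and its path. The path contains some $y^*$ with
$|\omega(y^*)-\omega(x)|<s$ which has no shadow.}

Take the first segment on which $|\omega(y)-\omega(x)|$ approaches $s$, and write
$\omega(y)-\omega(x)=\sum c_ma^m$ on it. For some $m\ge1$, the term $|c_m|\rho^m$ tends to $s$. Fix
$q>m$. If $L$ is the Gauss field of radius $\rho$, the $m$-th Hasse derivative in $a$ shows that
$$
\dist(\omega(y),CL^q)\ge|c_m|\rho^m\,.
$$
On the other hand, $\sum_{n_i<q}(-\tau)^n\partial^{(n)}\omega$ lies in $C\K^q$. Since $s$ is not
attained, $s_q=\dist(\omega,C\K^q)$ is therefore less than $s$. If $h_\nu x$ shadows $y$, then
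$\dist(\omega(y),CL^q)\le\max(r_2,s_q)$. This is impossible once $|c_m|\rho^m$ is close enough to $s$.

\smallskip
{\it Step 3. Fix a level $r^*>\max(r_5,|\omega(y^*)-\omega(x)|)$. Every $y$ on the path up to $y^*$ has
a shadow in $N_{r^*}(x)$.}

This holds at the start. It is an open condition on each segment. Indeed, let $x'=h_\nu x$ be a shadow,
and approximate $\nu$ by rational functions of $a$. Then $|\nu|$, $D_{r_1}(y,x')$ and $D_{r^*}(x',x)$
are continuous in $\rho$, because $h_\nu$ transports an orthonormal basis of $W_{r_1}\otimes\K$ to one
at $x'$. The last quantity stays zero by Lemma \ref{isolated}, since $|\omega(x')-\omega(x)|<r^*$.

Suppose that the assertion holds for $\rho<\rho_1$. Let $y$ and $L$ be the Gauss point and the field at
$\rho_1$. The ultraproduct $L'$ of the Gauss fields, as $\rho\to\rho_1$, is strongly separable over $L$.
The shadows give a point $x'\in N_{r^*}(x)$ over $L'$ with $D_{r_1}(y,x')\le\eps$. By Lemma
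\ref{stable}(a),(b) we can move $x'$ within $N_{r_1}(x')$ so that $x'=h_\nu x$ with $z=0$.

Join two copies of $L'$ over $L$ by Lemma \ref{amalg}. The two copies of $x'$ are regular and refer to
the same $y$. By b) and Lemma \ref{stable}(c), the two copies of $\nu$ differ by at most $\theta$. We may
preserve the norm of any one coordinate of this difference, so (\ref{dist}) gives
$\dist(\nu,L^d)\le\theta$. Choose $\nu_0\in L^d$ with $|\nu-\nu_0|\le\theta'$. Then
$x_0=h_{\nu_0}x$ lies in $N_{r_3}(x')$, by (N2). Hence $x_0\in N_{r^*}(x)$ and
$D_{r_3}(y,x_0)\le\eps_3$. Step 1 now gives a shadow of $y$ in $N_{r^*}(x)$.

\smallskip
Steps 2 and 3 contradict each other. So $E$ has an $f$-good exit. $\blacksquare$
\end{ssect}

\begin{ssect}{Proof of Theorem \ref{exits}.}\label{pf2}
By Lemma \ref{basic}(b) we may assume $E$ nondegenerate. Take $L$ and $q$ from Lemma \ref{start}, and
consider the tower
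$$
E^qL\subset E^{q/p}L\subset\dots\subset E^pL\subset E\,.
$$
Its steps are inseparable of degree $p$. All its fields are admissible and nondegenerate, with the same
transcendence degree and defect. The first has an exit. By Propositions \ref{visible} and \ref{hard}, a
field of the tower which has an exit has $f$-good exits for all $f$. By Lemma \ref{ascend}, the next field
then has an exit. $\blacksquare$
\end{ssect}

We need one more lemma to pass from exits to smooth algebras.

\begin{lemma}\label{smoothing}
Let $R=k[X_1,\dots,X_n]/I$ be a domain, mapped to a valuation ring $V$ by $X\mapsto\bar X$. Let
$Q_1,\dots,Q_c\in I$, where $c$ is the height of $I$, have a maximal Jacobian minor $\Delta$ with
$\pi=\Delta(\bar X)\ne0$. Suppose there are a smooth algebra $S$, a map $S\to V/\pi^3$, and a tuple
$X'\in S^n$ mapping to $\bar X$, such that $Q_j(X')\in\Delta(X')^3S$. Then $R\to V$ factors through a
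smooth algebra.
\end{lemma}

\begin{proof}
If $\pi$ is a unit, take $R[1/\Delta]$. Otherwise localize so that $S=k[u]/(P_1,\dots,P_l)$ with an
invertible $l\times l$ minor. Lift $X'$ to $k[u]$ and put $\delta=\Delta(X')$. The algebra
$k[u,w]/(P_i-\delta^3w_i)$ maps to $V$, and so does a smooth localization $S'$ of it. In $S'$ we have
$Q(X')=\delta^3b$.

Substitute $X=X'+(\delta y,\delta^2z)$, where $y$ corresponds to the columns of the square matrix $J$ with
determinant $\delta$. Then
$$
{\rm adj}(J)\,Q(X)=\delta^2\big(y+{\rm adj}(J)(\delta b+T(y,z))\big),\qquad T\in(z)+(y)^2\,.
$$
The point $\bar X$ corresponds to $y,z$ in the maximal ideal of $V$. There the bracket vanishes and has
invertible Jacobian in $y$. So a localization of its zero locus in $\Spec S'[y,z]$ is the spectrum of a
smooth domain $S''\to V$, in which $Q(X)=0$. Finally, $gI\subset(Q)$ for some $g$ with $g(\bar X)\ne0$. Hence
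$I$ vanishes in $S''$.
\end{proof}

\begin{ssect}{Proof of Theorem \ref{main}.}\label{pf1}
Let $R\subset V$ be finitely generated. We must factor this inclusion through a smooth algebra. We may take
$V$ to be a valuation ring of $K=\Frac R$, of transcendence degree $n$, and argue by induction on its rank.
Rank zero is generic smoothness.

\smallskip
{\it Step 1. Reductions.}
Let ${\mathfrak p}$ be a nonzero, nonmaximal prime of $V$. By induction $R\to V_{\mathfrak p}$ factors through
a smooth domain $S_0$, with generators $u_i$. Map a new variable $c$ to an element of
$V\setminus{\mathfrak p}$ which clears their denominators. Put $R'=R[c,cu_i]\subset S_0[c^{\pm1}]$. Then $R'$
maps to $V$ and $R'[1/c]$ is smooth. So in Lemma \ref{smoothing} for $R'$ we can take
$\pi\notin{\mathfrak p}$, and then ${\mathfrak p}\subset\pi^3V$. By induction $R'\to V/{\mathfrak p}$ factors
through a smooth algebra, and the lemma applies.

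So let the valuation be real. If it is discrete, $V$ is regular and \cite{P} applies. Otherwise $|K^\times|$ is
dense, and we may assume that the rational rank is at least two. For we can adjoin a variable $t$ whose absolute
value is independent of $|K^\times|$. Any finitely generated subalgebra of the new valuation ring maps back to
$V$, by specializing $t$ to an element of $K$ of nearly the same absolute value.

We now use induction on the transcendence defect $n-{\rm tr.deg}\,\gr K$. When it is zero, the valuation is
Abhyankar and \cite{KK} applies. Assume that it is positive.

\smallskip
{\it Step 2. An exit over $\hat K$.}
Let $X=\Spec A$ be a smooth model with $A\supset R$ and \'etale coordinates $u$. Define exits as in \ref{exit},
with $\Sigma_0$ lifting a transcendence basis of $\gr K$. The remarks on the critical radius hold with $\gr K$ in
place of $\wt E$. If $[\hat K:\hat K^p]<p^n$, the proof of Lemma \ref{basic}(b) gives an exit with $\rho_0=0$.

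Otherwise let $C$ be the Hahn series field $k((\R))$, and let $E=\Frac(K\otimes_kC)$ with the tensor norm. This
norm is multiplicative because $\gr K\otimes_k\gr C$ is a domain. The field $E$ is admissible and has positive
defect. Theorem \ref{exits} gives an exit over $\hat E$, which is an exit for $K$ as well. It is witnessed by
strict inequalities between the absolute values of finitely many elements $\sum g_j\otimes c_j$. Here we may take
the $|c_j|$ distinct.

Let $C_0\subset C$ be a finitely generated algebra containing all the data and the $c_j^{-1}$. Rational points are
dense in a tropical variety and are realized by arcs \cite[3.2.3]{MS}. So there are maps $C_0\to k((t))$ for which
the orders of the $c_j$ are as nearly proportional to $-\log|c_j|$ as we wish. Substitute for $t$ an element of
$K$ of suitable absolute value, avoiding the finitely many values at which two terms $g_jc_j$ have the same size.
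All the inequalities survive, and we obtain an exit $\phi$ over $\hat K$.

In both cases we may assume that $\phi u\in A[a]^n$, after a small perturbation and a localization.

\smallskip
{\it Step 3. The exit is invertible.}
Let $w_\rho$ be the Gauss point of radius $\rho$ in the Berkovich space of $X\times{\mathbb A}^1$, and $M_\rho$ its
completed residue field. On
$$
Z=\{(x_1,a,x_2):\ (\phi u)(x_1,a)=u(x_2)\}
$$
the disc $\phi$ defines points $\zeta_\rho$ with residue field $M_\rho$. The two projections $(x_1,a)$ and
$(x_2,a)$ are \'etale at $\zeta_{\rho_0}$ and send it to $w_{\rho_0}$. The second induces the isometric endomorphism
$\Phi$ of $M=M_{\rho_0}$ given by $\phi$ and $a\mapsto a$. We claim that $\Phi$ is surjective. This is clear if
$\rho_0=0$, so let $\rho_0>0$. Then $[\hat K:\hat K^p]=p^n$.

Let $\Omega\supset K$ be a large algebraically closed base field. Let $T$ be the set of $k$-embeddings
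$y:K\to\Omega$ with $|g(y)-g|<|g|$ for all $g\ne0$, and let $\bar T$ be its quotient by nearness. Evaluating $\phi$
at $a\in\Omega$, $|a|\le\rho_0$, gives a map $\Phi_a:T\to T$ with
$$
\delta(\Phi_ay,\Phi_{a'}y')\le\max\big(\delta(y,y'),\,|a-a'|/\rho_0\big)\,.
$$
So $\Phi_a$ acts on $\bar T$ and commutes there with the automorphisms of $\Omega$ which are trivial on
$\gr\Omega$. These are transitive, by (K). Hence every $\Phi_a$ is surjective on $\bar T$, and a composite of such
maps which fixes one class is the identity.

The analytic map $(a_0,\dots,a_n)\mapsto\Phi_{a_0}\cdots\Phi_{a_n}x$ goes from a closed polydisc of dimension $n+1$
to $X$. Its fibre through $0$ is an affinoid of positive dimension, whose reduction is finite over that of the
polydisc. So the fibre has a point with some coordinate $a=a_i$ generating the Gauss extension $M$ of $\hat K$. For
this $a$, the map $\Phi_a$ is injective on $\bar T$.

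The extension $M/\Phi M$ is finite and separable. A $\Phi M$-embedding $M\to\Omega$ restricts to some $y\in T$ with
$\Phi_ay=\Phi_ax$. So it lies at distance $\theta<1$ from the inclusion. As in \ref{taylor}, but without normalizing
$|t_i|$, choose $t$ whose monomials are $\lambda$-orthogonal over $\hat K^p$. The determinant of
$t_j\partial_{t_j}(\Phi t_i)/\Phi t_i$ has constant term $1$, so its norm is at least $1$. By Lemma \ref{near}(c), the
monomials in $\Phi t$ and $a$ form a $\lambda^c$-orthogonal basis of $M$ over $M^p$. They are fixed by the embedding,
so $\theta\le\theta^p\lambda^{-c}$. Letting $\lambda\to1$ gives $\theta=0$, which proves the claim.

\smallskip
{\it Step 4. Conclusion.}
An \'etale map inducing an isomorphism of completed residue fields is a local isomorphism \cite[3.4.1]{B}. So $Z$
defines an isomorphism $\Phi$ between neighbourhoods of $w_{\rho_0}$. Let $\Psi$ be its inverse, and let $\Delta$ be a
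nonzero minor for $R$ as in Lemma \ref{smoothing}. Near $w_{\rho_0}$ we have $|\Psi^*g-g|<|g|$, when $g$ is $\Delta$ or
a nonzero generator of $R$.

Fix two elements of $K$ with independent absolute values. Choose a monomial $g_0$ in them such that $\rho=|g_0|$ is
slightly greater than $\rho_0$. Define a new valuation on $K$ by $|g|'=|\phi g|_{M_\rho}$, with ring $V'$ and
completion $K'$. It agrees with the old one on any prescribed finite set, if $\rho$ is close enough to $\rho_0$. Its
graded ring contains the leading forms of $\Sigma_0$ and a nonconstant polynomial in $a$. So its transcendence defect
is smaller, and $V'$ is ind-smooth by induction.

The annulus $|a|=\rho$ over $K'$ contains $\Phi(w_\rho)$, and it lies in the domain of $\Psi$ when $\rho$ is close to
$\rho_0$. Indeed, a given polynomial $\sum g_ma^m$ then has a unique dominant term, so its absolute value on the whole
annulus is $\max|g_m|\rho^m$. With $b=a/g_0$, we obtain homomorphisms
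$$
R\ \xrightarrow{\ \Psi^*\ }\ K'^\circ\langle b,b^{-1}\rangle\ \xrightarrow{\ \Phi^*\ }\ M_\rho^\circ\,,
$$
whose composite is the inclusion.

Approximate the images of the generators of $R$ by a tuple $X'$ in $V'[b^{\pm1}]$, to precision $|\Delta|^3$. Then
$\Delta(X')=\Delta\cdot(1+m)$ with $\|m\|<1$. After inverting $1+m$ we have $Q_j(X')\in(\Delta(X')^3)$. The localized
ring is ind-smooth, so these relations hold in a smooth algebra $S$ which maps to $M_\rho^\circ/\Delta^3$. The latter is
a localization of the polynomial ring $(V/\Delta^3)[a/g_0]$. Specializing $a/g_0$ to a general element of $k$ gives a map
$S\to V/\Delta^3$. Lemma \ref{smoothing} completes the proof. $\blacksquare$
\end{ssect}

\end{document}
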